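# Maximum flow in directed planar graphs in O(n log log n) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a maximum $st$-flow and a minimum $st$-cut in an $n$-vertex directed planar graph with real capacities in $O(n\log\log n)$ time. The best previous bound was $O(n\log n)$, due to Borradaile and Klein (2006). We also compute shortest paths in planar digraphs with integer lengths at least $-W$ in $O(n\log\log(nW))$ time. This gives perfect matchings in bipartite planar graphs in $O(n\log\log n)$ time. Both algorithms use a new procedure that detects negative cycles in a dense distance graph in time nearly linear in its number of vertices.

## 1. Introduction

Mozes, Nussbaum and Weimann [MNW] studied dense distance graphs with the aim of obtaining faster planar algorithms for minimum cut, maximum flow, and shortest paths with negative lengths. To my knowledge, the best previous bounds are the following.

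* **Maximum flow and minimum $st$-cut.** In directed planar graphs the bound is $O(n\log n)$ [BK, E]. It was refined in [MNW] to $O(n\log p)$ when a path of $p$ edges joins $s$ to $t$. Better worst-case bounds were known in special cases: $O(n\log\log n)$ for undirected graphs [INSW], and $O(n)$ for unit capacities [EK] or when $s$ and $t$ share a face [HKRS]. The directed *global* minimum cut can be found in $O(n\log\log n)$ time [MNNW].
* **Negative lengths.** The bound $O(n\log^2n/\log\log n)$ of [MW] was improved to $O(n\log(nW))$ for integer lengths at least $-W$ by Karczmarz [Ka], and recently to $O(n\log n)$ for real lengths by Najar and Zabokritskiy [NZ]. Bipartite planar perfect matching takes $O(n\log n)$ time [Ka].
* **Negative cycles in dense distance graphs.** For $N$ vertices the bound is $\tilde O(N^{3/2}\log W)$ [Ka]. That paper poses the problem of matching the $\tilde O(N)$ bound known for nonnegative lengths [FR].

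We improve all three. The algorithms are deterministic.

**Theorem 1.** A maximum $st$-flow and a minimum $st$-cut in a directed planar graph with nonnegative real capacities can be computed in $O(n\log\log n)$ time.

**Theorem 2.** In a planar digraph with integer lengths at least $-W$, where $W\ge2$, one can compute single-source shortest paths, or report that there is a negative cycle, in $O(n\log\log(nW))$ time.

By the reduction of Miller and Naor [MN], Theorem 2 finds a perfect matching in a bipartite planar graph, if there is one, in $O(n\log\log n)$ time.

The third result concerns *Monge graphs*. These are defined in Section 2 and include dense distance graphs.

**Theorem 3.** Given a Monge graph of size $N$ with real lengths at least $-\Delta$, and $\varepsilon>0$, one can in $N\log^{O(1)}N\cdot\log(2+\Delta/\varepsilon)$ time either correctly report that there is a negative cycle, or find a potential under which all reduced lengths are at least $-\varepsilon$. For integer lengths at least $-W$, one can report that there is a negative cycle or find a feasible potential in $N\log^{O(1)}N\cdot\log W$ time.

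**Outline.** As in [INSW], we divide the dual graph into pieces of polylogarithmic size and compress each piece into a dense distance graph. Polylogarithmic work per boundary vertex is then affordable. The undirected algorithm relies on a known path that some minimum cut crosses only once. In a directed graph a shortest dual path need not have this property. We proceed in three steps.

1. We approximate each Monge matrix within a constant factor by a sparse nonplanar digraph. A negative-length algorithm for general graphs, run on the approximation, removes a constant fraction of the negativity. This proves Theorems 2 and 3 (Section 3).
2. We binary search for the flow value. Distances in a piece that surrounds $s$ depend on the value being tested, and we cannot afford to recompute them. We show that a constant number of sheets of the piece's universal cover, selected using a maximum flow of the piece, capture every minimum cut. This yields an almost maximum flow (Section 4).
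3. That flow contains a path which every minimum cut crosses exactly once. We solve the residual problem exactly by divide and conquer along this path (Section 5).

Step 3 builds on the undirected algorithms of Reif [R] and Hassin and Johnson [HJ], and on the infinite-capacity paths of [BKMNW]. The universal cover was used to analyze planar flows in [E]. Step 1 is related in spirit to sparse reachability certificates [S] and to obtaining exact distances from approximate ones [KS].

## 2. Preliminaries

We use a real RAM with arithmetic and comparisons but no rounding of reals, together with word operations on $O(\log n)$-bit integers. Input graphs have $O(n)$ arcs.

Each edge of a plane graph has two opposite *darts*, whose lengths may differ. A function on darts extends to walks by summation. Given lengths $\ell$, a *potential* $\varphi$ defines reduced lengths $\ell(uv)+\varphi(u)-\varphi(v)$. It is *$\varepsilon$-feasible* if all of these are at least $-\varepsilon$, and *feasible* if all are nonnegative.

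A matrix is *Monge* if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$. A *Monge graph* is a family of Monge matrices, with constant-time access to entries, whose rows and columns are labelled by vertices. Labels may repeat. Each entry is the length of an arc from its row label to its column label. The *size* is the total number of vertices, rows and columns. Monge graphs are closed under adding constants to rows or columns, reversing all arcs, and taking induced subgraphs.

### Results we quote

**(A)** Single-source shortest paths in a planar digraph with nonnegative lengths take $O(n)$ time [HKRS].

**(B)** In $O(n)$ time, a triangulated plane graph can be divided into $O(n/r)$ regions of $O(r)$ vertices each. Each region shares $O(\sqrt r)$ *boundary vertices* with other regions, and these lie on $O(1)$ faces of the region [KMS].

**(C)** Planar maximum flow takes $O(n\log n)$ time [BK]. All flow cycles of a planar flow can be cancelled in $O(n)$ time [KN].

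**(D)** A connected plane graph with $k$ edges, nonnegative lengths and a chosen face can be preprocessed in $O(k\log k)$ time for the following $O(\log k)$-time queries. For $u$ on that face, return the distance from $u$ to a given vertex [Kl], or compare two vertices in the preorder of the embedded shortest-path tree rooted at $u$ [GMWW].

**(E)** Suppose such a graph has $q$ terminals on $O(1)$ faces. In $O((k+q^2)\log k)$ time one can build a Monge graph on the terminals in which the shortest arc from $u$ to $v\ne u$ has length $\operatorname{dist}(u,v)$, and each terminal labels $O(\log k)$ rows and columns. We call it the *dense distance graph* (DDG). See [FR] for terminals on one face and [MW, §4.4] for pairs of faces.

**(F)** Dijkstra's algorithm, with arbitrary initial labels, can be run on a nonnegative Monge graph of size $N$ in $N\log^{O(1)}N$ time. This is [FR] with the range-minimum structure of [KMNS]; see [MNW, §§2–3].

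**(G)** In any digraph with $m$ arcs and polynomially bounded integer lengths, one can compute single-source distances or detect a negative cycle deterministically in $m\log^{O(1)}m$ time [HJS, Li]. The randomized algorithm of [BNW] could be used instead.

**(H)** In a planar digraph with real lengths, one can find a feasible potential, or decide that there is a negative cycle, in $O(n\log n)$ time [NZ, Theorem S1.1 and Proposition S6.1].

Only Theorem 2 uses the recent preprint (H). With [MW] in its place, that theorem holds with the bound $O(n(\log\log(nW))^2)$.

Results (D)–(F) also apply to negative lengths when a feasible potential is given. They only add, subtract and compare lengths, so lengths may be lexicographically ordered vectors of constant dimension.

### Pieces

**Lemma 4.** Let $H$ be a connected simple plane graph with $O(n)$ vertices and maximum degree 3. In $O(n)$ time we can subdivide $O(n/\sqrt r)$ edges by new vertices, called *ports*, and partition the edges into connected *pieces* such that:

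1. each port is a leaf of exactly two pieces, and every other vertex lies in one piece;
2. each piece has $O(r)$ edges and $O(\sqrt r)$ ports;
3. the ports of a piece lie on at most $h=O(1)$ of its faces, called *holes*, and its other faces are faces of $H$.

*Proof.* Apply (B) to a triangulation of $H$. Subdivide once each edge of $H$ incident to a boundary vertex. A piece is a component of $H$ minus the ports, together with its edges to ports. Each boundary vertex is the centre of a piece with at most three edges, and (1) follows.

Any other piece lies within one region and has at most three ports per boundary vertex of that region. Each of its ports is connected to one of the $O(1)$ special faces of the region by a half-edge and a boundary vertex, both outside the piece. So the ports lie on $O(1)$ faces of the piece. Finally, since $H$ is connected, a face of a piece with no port on it contains no further part of $H$. ∎

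Let $\nu=O(n/\sqrt r)$ be the number of ports. The squares of the port counts of the pieces sum to $O(n)$. Hence applying (C), (D), (E) or (H) to all pieces, and computing all port-to-port distances within pieces, takes $O(n\log r)$ time. If there is only one piece, (C) or (H) already solves our problems within this bound. We therefore assume that every piece has a port.

**Lemma 5.** Suppose we have a feasible potential for each piece, and a function $\varphi$ on the ports such that $\varphi(v)\le\varphi(u)+\operatorname{dist}_B(u,v)+\varepsilon$ for all ports $u,v$ of each piece $B$. Then $\varphi$ extends to an $\varepsilon$-feasible potential on $H$ in $O(n\log r)$ time.

*Proof.* In each piece $B$, use Dijkstra's algorithm to compute $\psi_B(v)=\min_u(\varphi(u)+\operatorname{dist}_B(u,v))$, where $u$ ranges over the ports of $B$. This potential is feasible on $B$, and $\psi_B\le\varphi\le\psi_B+\varepsilon$ on the ports. Use $\varphi$ on the ports and $\psi_B$ elsewhere. Compared with $\psi_B$, each reduced length drops by at most $\varepsilon$. ∎

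## 3. Negative lengths

**Lemma 6.** Let $M$ be a nonnegative Monge matrix with $k$ rows and columns in total, and let $\tau>0$. In $O(k\log k)$ time we can delete all rows and columns with no entry at most $\tau$, and find for each remaining row an interval of remaining columns that contains all of the row's entries at most $\tau$ and only entries at most $3\tau$.

*Proof.* Compute all row and column minima [AKMSW] and perform the deletion. Every remaining row and column still has an entry at most $\tau$. For columns $j_1<j<j_2$ we claim that

$$M_{ij}\le\max(M_{ij_1},M_{ij_2})+\tau. \tag{1}$$

Choose $i'$ with $M_{i'j}\le\tau$. The case $i'=i$ is trivial. If $i'>i$, then $M_{ij}+M_{i'j_2}\le M_{ij_2}+M_{i'j}$. If $i'<i$, then $M_{i'j_1}+M_{ij}\le M_{i'j}+M_{ij_1}$. Nonnegativity gives (1).

Fix a row $i$ and a column $j_0$ with $M_{ij_0}\le\tau$. If the last entry of the row is at most $2\tau$, let $j^+$ be the last column. Otherwise bisect, keeping an entry at most $2\tau$ on the left and a larger one on the right. This needs no monotonicity, and finds $j^+\ge j_0$ with $M_{ij^+}\le2\tau<M_{i,j^++1}$. An entry at most $\tau$ to the right of $j^+$ would force $M_{i,j^++1}\le2\tau$ by (1), so there is none.

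Find $j^-\le j_0$ symmetrically. By (1), all entries in $[j^-,j^+]$ are at most $3\tau$. ∎

**Lemma 7.** Given a Monge graph $K$ of size $N$ with lengths at least $-\Delta<0$, we can in $N\log^{O(1)}N$ time either correctly report that there is a negative cycle or find an $\frac{11}{12}\Delta$-feasible potential.

*Proof.* Scale so that $\Delta=10$. For an arc of length $x$ put $y=x+11\ge1$. We build a digraph $K'$ containing the vertices of $K$.

For each matrix and each $\tau=1,2,4,\dots,2^{\lceil\log_2 4N\rceil}$, apply Lemma 6 to the $y$-values and add the following gadget. Build a balanced binary tree over the remaining columns, with zero-length arcs directed towards the leaves. Join each leaf to its column label by a zero-length arc. Join each remaining row's label to the $O(\log N)$ tree nodes that exactly cover its interval, by arcs of length $3\tau-11$.

The graph $K'$ has $O(N\log^2N)$ arcs, with integer lengths between $-8$ and $O(N)$. Add a source with zero-length arcs to the vertices of $K$, and apply (G).

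A path through a gadget corresponds to an arc of $K$ with $y\le3\tau$. Its length $3\tau-11$ is thus at least the length of that arc. So if $K'$ has a negative cycle, then so does $K$.

Otherwise we obtain distances $\psi$, with $-8N\le\psi\le0$ on the vertices of $K$. Every arc $uv$ of $K$ satisfies

$$\psi(v)-\psi(u)\le 6y-11=6x+55.$$

Indeed, if $y\le4N$, use the gadget with $y\le\tau<2y$. If $y>4N$, then $6y-11\ge8N$. Under the potential $\psi/6$, every reduced length is therefore at least $-55/6=-\frac{11}{12}\Delta$. ∎

**Proof of Theorem 3.** Apply Lemma 7 to the current reduced lengths $O(\log(2+\Delta/\varepsilon))$ times, and add up the potentials.

For integer lengths take $\varepsilon=1/(2N)$. If a potential is returned, every simple cycle has length at least $-1/2$, hence at least 0. Add $\varepsilon$ to all lengths, which makes the potential feasible. Use (F) to compute shortest paths from a new source joined to all vertices by zero-length arcs. The perturbation changes the length of a simple path by less than 1, so these paths are also shortest for the original lengths. Their original lengths form a feasible potential. ∎

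**Proposition 8.** Let $H$ be divided as in Lemma 4, with lengths at least $-\Delta$ and a feasible potential given for each piece. We can correctly report that there is a negative cycle, or find an $\varepsilon$-feasible potential on $H$, in time

$$O(n\log r)+\nu\log^{O(1)}n\cdot\log(2+\Delta/\varepsilon).$$

*Proof.* The union of the DDGs of the pieces is a Monge graph of size $O(\nu\log r)$ with lengths at least $-O(r\Delta)$. Apply Theorem 3 and then Lemma 5. ∎

**Proof of Theorem 2.** Make the graph connected, and give all missing darts length $nW$. Replace each vertex of degree above 3 by a path of zero-length edges, preserving the embedding. These steps neither create nor destroy negative cycles.

Apply Lemma 4 with $r=\lceil\log^\alpha(nW)\rceil$ for a large constant $\alpha$. Give one half of each subdivided edge its original lengths and the other half length zero. Let $n'$ be the resulting number of vertices. Run (H) on each piece, and then apply Proposition 8 with $\varepsilon=1/(2n')$. This takes $O(n\log\log(nW))$ time.

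If no negative cycle is reported, then by integrality there is none. Delete the darts added in the first step, add $\varepsilon$ to all reduced lengths, and run (A). As in the previous proof, the resulting tree is a shortest-path tree for the original lengths. ∎

## 4. An almost maximum flow

### 4.1 Duality

Triangulate the input graph $G$ with edges of capacity zero. Apply Lemma 4 to its cubic dual $H$, with $r=\lceil\log^\alpha n\rceil$. Subdividing an edge of $H$ doubles an edge of $G$; we give the new copy capacity zero. From now on $G$ and $H$ denote the resulting graphs. They have $m=O(n)$ edges, and we identify their darts.

The exponents in all bounds $\nu\log^{O(1)}n$ below do not depend on $\alpha$. We choose $\alpha$ so that these bounds are $O(n)$. Note that $n\log r=O(n\log\log n)$.

Let $c\ge0$ be the dart capacities and $\lambda^*$ the maximum flow value. A *flow* is an antisymmetric function $f$ on darts that is conserved at all vertices other than $s,t$. It is *feasible* if $f\le c$, and its value is denoted $|f|$. An acyclic flow of nonnegative value decomposes into simple $s$–$t$ paths of total weight $|f|$, using only darts with positive flow.

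Let $\pi$ be the unit flow along a simple $s$–$t$ path of $G$, and put $\ell_\lambda=c-\lambda\pi$. We use the following standard facts [MN, E].

* A simple cycle $C$ of $H$ is the set of darts of $G$ leaving some nonempty proper vertex set $S$. So $\pi(C)\in\{-1,0,1\}$. Moreover $\lambda^*$ is the least $c(C)$ over simple cycles with $\pi(C)=1$. We call a minimizer a *minimum cycle*.
* The flows of value $\lambda$ are exactly the functions $f(uv)=\lambda\pi(uv)+\varphi(v)-\varphi(u)$, where $uv$ is a dart of $H$ and $\varphi$ is a potential on $H$. One converts between $f$ and $\varphi$ in linear time. The reduced lengths of $\ell_\lambda$ are $c-f$.
* Hence, for $\lambda\ge0$, the lengths $\ell_\lambda$ have no negative cycle if and only if $\lambda\le\lambda^*$. In particular, every closed walk with $\pi=1$ has capacity at least $\lambda^*$.

The dual $G_B$ of a piece $B$ is obtained from $G$ by contracting all edges outside $B$. Its vertices are the holes of $B$ and some vertices of $G$. Let $s_B,t_B$ be the images of $s,t$.

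If $s_B\ne t_B$, use (C) to compute an acyclic maximum flow $f_B$ in $G_B$. Its value $\mu_B$ is at least $\lambda^*$. If $s_B=t_B$, put $\mu_B=\infty$. In this case $\pi$ is a circulation in $G_B$, so $\pi(uv)=\sigma(v)-\sigma(u)$ on $B$ for some integer function $\sigma$.

**Lemma 9.** For any $\lambda\in[0,\lambda^*]$, feasible potentials for $\ell_\lambda$ on all pieces can be computed in $O(n\log r)$ time.

*Proof.* For $\lambda=0$ use zero. Otherwise use the potential of the flow $(\lambda/\mu_B)f_B$ if $s_B\ne t_B$, and use $-\lambda\sigma$ if $s_B=t_B$. ∎

Let $\beta$ be the largest bottleneck capacity of an $s$–$t$ path, so that $\beta\le\lambda^*\le m\beta$. We compute it in $O(n\log\log n)$ time as follows. Split the darts into $\Theta(\log n)$ equal groups of consecutive capacities by repeated median finding. Insert the groups in decreasing order, maintaining the set reachable from $s$, until $t$ is reached. Then sort the last group and repeat the search, inserting that group's darts one at a time.

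If $\beta=0$, the zero flow is maximum. Assume from now on that $\beta>0$.

### 4.2 Unrolling the pieces

For a piece $B$, let $B^\infty$ have vertices $(v,j)$ for $v\in V(B)$ and $j\in\mathbb Z$. For each dart $uv$ of $B$ and each $j$, it has a dart $(u,j)\to(v,j+\pi(uv))$ of length $c(uv)$. This graph is the preimage of $B$ in the universal cover of the sphere punctured at $s$ and $t$. So it is a plane graph.

**Lemma 10.** In $O(n\log r)$ total time we can find, for each piece $B$, a subgraph $\tilde B\subseteq B^\infty$ such that:

1. $\tilde B$ has $O(1)$ copies $(v,j)$ of each vertex, all with $|j|=O(r)$;
2. in each component of $\tilde B$, the copies of ports lie on $O(1)$ faces;
3. for every minimum cycle $C$, every subpath of $C$ contained in $B$ has a lift in $\tilde B$.

*Proof.* If $s_B=t_B$, take the copy of $B$ on the vertices $(v,\sigma(v))$, with $\sigma$ normalized to vanish at some vertex.

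Otherwise write $\mu=\mu_B$. Let $\varphi$ be the potential of $f_B$, normalized in the same way. Define the *height* of $(v,j)$ to be $\varphi(v)+j\mu$. Along any lift of a dart $d$, the height changes by $f_B(d)$. Let $\tilde B$ be induced by the vertices whose height lies in

$$[-(h+2)\mu,\ 2\mu).$$

Each vertex has $h+4$ copies. Since $|f_B|\le\mu$ on every dart, $|\varphi|=O(r\mu)$. So the copies have $|j|=O(r)$, and binary search finds them in $O(\log r)$ time per vertex. This proves (1).

For (2), the preimage of the face $s_B$ is connected and disjoint from $\tilde B$. It therefore lies in one face of each component, and the same holds for $t_B$. Every other hole lifts to a sequence of faces whose heights differ by successive shifts of $\mu$. At most $\mu$ units of the acyclic flow $f_B$ leave any vertex of $G_B$, so the height varies by at most $\mu$ around each lifted face. Hence only $O(1)$ lifts of the hole touch $\tilde B$, and each of them lies in one face of each component.

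For (3), let $C$ be the set of darts leaving $S\subset V(G)$, and put

$$f^+=\sum_{d\in C\cap B}\max(f_B(d),0),\qquad f^-=\sum_{d\in C\cap B}\max(-f_B(d),0).$$

Then $f^+\le c(C)=\lambda^*\le\mu$. Decompose $f_B$ into simple paths of $G_B$ of total weight $\mu$. Each path visits at most $h$ holes, so its darts form at most $h+1$ paths of $G$. A path of $G$ enters $S$ at most once more often than it leaves $S$. Therefore

$$f^-\le f^++(h+1)\mu\le(h+2)\mu.$$

So the net height change along any subpath of $C$ in $B$ lies in $[-(h+2)\mu,\mu]$. This applies to all prefixes of the subpath too. The lift that starts at a height in $[0,\mu)$ thus stays in $\tilde B$. ∎

### 4.3 Searching for the value

**Proposition 11.** Let $\gamma=\beta/(2m)$. A feasible flow $f$ with $|f|>\lambda^*-\gamma$ can be computed in $O(n\log\log n)$ time.

*Proof.* Put $\varepsilon=\gamma/(m+3)$ and $\Lambda=\min(m\beta,\min_B\mu_B)$, so that $\Lambda\ge\lambda^*$. Compute, once, the DDG of every component of every $\tilde B$, with the port copies as terminals.

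For $\lambda\in[0,\Lambda]$ define a graph $K_\lambda$ on the ports. Each DDG arc $(u,i)\to(v,j)$ of length $w$ becomes an arc $uv$ of length $w-\lambda(j-i)$. This only relabels rows and columns and adds constants to them. So $K_\lambda$ is a Monge graph of size $O(\nu\log r)$, with lengths at least $-O(r\Lambda)$.

To test $\lambda$, apply Theorem 3 to $K_\lambda$ with error $\varepsilon/\nu$. Since $\Lambda/\varepsilon$ is polynomial in $n$, this takes $\nu\log^{O(1)}n$ time. There are two outcomes.

* *A negative cycle is reported.* Each arc $uv$ of $K_\lambda$ has length at least the $\ell_\lambda$-length of some $u$–$v$ walk in $H$. Hence $\lambda>\lambda^*$.
* *A potential is returned.* We claim that $\lambda\le\lambda^*+\varepsilon$. Let $C$ be a minimum cycle. If $C$ contains no port, it lies in one piece, so $\Lambda=\lambda^*$ and the claim holds. Otherwise split $C$ at its ports. By Lemma 10, $K_\lambda$ has a closed walk with at most $\nu$ arcs and length at most $\ell_\lambda(C)=\lambda^*-\lambda$. The potential shows that this length is at least $-\varepsilon$.

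Bisect $[0,\Lambda]$, keeping the lower end at most $\lambda^*+\varepsilon$ and the upper end at least $\lambda^*$. After $O(\log n)$ tests the ends differ by at most $\varepsilon$. Subtracting $\varepsilon$ from the lower end gives $\lambda_0\in[\lambda^*-2\varepsilon,\lambda^*]$, which is positive.

Lemma 9 and Proposition 8 give an $\varepsilon$-feasible potential for $\ell_{\lambda_0}$. This is a flow of value $\lambda_0$ that is at most $c+\varepsilon$ on every dart. Cancel its cycles by (C), and lower each positive flow that exceeds its capacity to that capacity. The total decrease is at most $m\varepsilon$.

It remains to restore conservation. Scan the vertices other than $s,t$ in topological order, lowering the outflow wherever it exceeds the inflow. This moves deficits forward without increasing their total, so in all $t$ loses at most $m\varepsilon$. Then scan in reverse order, lowering the inflow wherever it exceeds the outflow. This does not change the flow into $t$. The result is a feasible flow of value at least $\lambda^*-(m+2)\varepsilon>\lambda^*-\gamma$. ∎

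## 5. The exact maximum flow

Call an instance *one-way* if it comes with a simple $s$–$t$ path $Z=z_1,\dots,z_p$ of darts of $G$ such that the reverse of each $z_j$ has capacity greater than $(p+1)U$. Here $U$ is the total capacity of all darts other than these $p$ *reverse darts*.

**Proposition 12.** A maximum flow in a one-way instance can be computed in $O(n\log\log n)$ time.

**Proof of Theorem 1, given Proposition 12.** Let $f$ be the flow of Proposition 11. Then $|f|>\beta/2=m\gamma$, so every $st$-cut has a dart with flow at least $\gamma$. A graph search therefore finds a simple $s$–$t$ path $Z$ of such darts.

In the residual network $c-f$, the maximum flow value is less than $\gamma$, while the reverse darts of $Z$ have capacity at least $\gamma$. So no minimum cut contains a reverse dart. Raise their capacities to make the instance one-way; this does not change the maximum flow value.

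Compute a maximum flow $g$ of that instance and cancel its cycles. Now $g$ is less than $\gamma$ on every dart, so it is feasible for $c-f$. Thus $f+g$ is a maximum flow. A search in its residual graph gives a minimum cut. ∎

The rest of this section proves Proposition 12. The symbols $c$, $\lambda^*$ and $\mu_B$ now refer to the one-way instance, and $\pi$ is the unit flow along $Z$. We recompute the flows $f_B$ accordingly.

### 5.1 Cutting the dual open

The cut around $s$ contains no reverse dart, so $\lambda^*\le U$. Hence a minimum cycle has no reverse dart and exactly one dart of $Z$.

Since $Z$ contains no cycle of $G$, deleting its edges from $H$ leaves a connected graph $H-Z$. Simple paths there have length at most $U$. A simple path with a reverse dart has $\ell_{\lambda^*}$-length greater than $(p+1)U-p\lambda^*\ge U$. Thus *no $\ell_{\lambda^*}$-shortest path of $H$ uses a reverse dart*.

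We break ties as in [EFL]. Send one unit from every vertex of $G$ to a root along a spanning tree, and let $\zeta$ be the resulting antisymmetric function on darts. Every simple cycle $C$ of $H$ is a cut of $G$, so $\zeta(C)\ne0$. Set $\kappa(z_j)=1$ and $\iota(z_j)=j$, and let $\kappa$ and $\iota$ vanish on all other darts. We use the lexicographically ordered lengths

$$L_\lambda(d)=\big(\ell_\lambda(d),\,1,\,\zeta(d),\,\kappa(d),\,\iota(d)\big).$$

The last two coordinates record how many darts of $Z$ a walk uses and the sum of their indices.

For $0\le\lambda\le\lambda^*$, a feasible potential for $\ell_\lambda$ makes all these vectors positive, so every nonempty closed walk has positive length. Shortest paths are unique in every subgraph. Otherwise there would be two internally disjoint shortest paths with the same ends, forming a simple cycle with $\zeta=0$.

Write $z_j=x_jy_j$ as a dart of $H$. Let $D$ be $H-Z$ together with new leaves $a_j,b_j$, attached by zero-length edges $a_jy_j$ and $x_jb_j$. Lengths in $D$ do not depend on $\lambda$. Cutting the sphere along $Z$ draws $D$ in a closed disk, whose boundary meets $D$ exactly in

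$$a_1,\dots,a_p,b_p,\dots,b_1,$$

in this cyclic order.

Let $R_{ij}$ be the shortest path from $a_i$ to $b_j$ in $D$. Its complement in the disk has two components. The one containing the boundary arc between $b_1$ and $a_1$ is *below* the path, and the other is *above* it. Put $Q_j=R_{jj}$, and let $C_j$ be the cycle of $H$ formed by $z_j$ and $Q_j$. Then $\lambda^*=\min_jc(C_j)$.

**Lemma 13.**

(a) As $j$ increases, a fixed vertex is first above $Q_j$, then on it, then below it. Any of these stages may be empty.

(b) If $j$ and $j'$ lie strictly between $i$ and $k$, then $R_{jj'}$ has no vertex below $Q_i$ or above $Q_k$, and it contains every common vertex of $Q_i$ and $Q_k$.

*Proof.* We first show that if $i<i'$ and $j<j'$, then no point of $R'=R_{i'j'}$ is below $R=R_{ij}$. The ends of $R'$ are above $R$, so we may assume that the paths meet. Let $x$ and $y$ be the first and last vertices of $R'$ on $R$.

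If $y$ strictly preceded $x$ on $R$, then $R'[a_{i'},x]$ and $R'[y,b_{j'}]$ would be disjoint paths with interleaved ends in the closed disk above $R$. This is impossible. So $R'[x,y]=R[x,y]$ by uniqueness, and the claim follows. Symmetrically, no point of $R$ is above $R'$.

For (a), let $j<k$. The region below $Q_j$ is connected and avoids $Q_k$, so it lies below $Q_k$. Symmetrically, the region above $Q_k$ lies above $Q_j$.

The first part of (b) is the claim above. By the same claim, a common vertex of $Q_i$ and $Q_k$ is neither above nor below $R_{jj'}$, so it lies on that path. ∎

### 5.2 The slab tree

For $0\le i<k\le p+1$, let $X(i,k)$ be the set of ports that are neither below $Q_i$ nor above $Q_k$. Conditions involving $Q_0$ or $Q_{p+1}$ are omitted. The pair $(i,k)$ is *pinched* if $1\le i<k\le p$ and some port lies on both $Q_i$ and $Q_k$.

The *slab tree* has root $(0,p+1)$. A node $(i,k)$ is a leaf if $k=i+1$, if $X(i,k)$ is empty, or if it is pinched. Otherwise it has *midpoint* $j=\lfloor(i+k)/2\rfloor$ and children $(i,j)$ and $(j,k)$.

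An index is *inside* $(i,k)$ if it lies strictly between $i$ and $k$. Each of $1,\dots,p$ is either the midpoint of exactly one internal node or inside exactly one leaf.

**Lemma 14.** The slab tree and its sets $X(i,k)$ have total size $O(\nu\log n)$. In $O(n\log r)+\nu\log^{O(1)}n$ time we can compute them, together with the length of $Q_j$ for every midpoint $j$ and a common port for every pinched leaf.

*Proof.* Suppose a port belongs to the sets of three nodes at the same depth, and let $(i,k)$ be the middle one. By Lemma 13(a), the port lies on both $Q_i$ and $Q_k$, so this node is a leaf. Thus each port belongs to at most two internal nodes per depth. The depth is $O(\log n)$, internal nodes have nonempty sets, and each leaf's set is contained in its parent's. This gives the size bound.

Cutting along $Z$ splits the pieces into connected *cells* of $D$. The ports and the vertices $a_j,b_j$ are leaves of their cells. They lie on $O(1)$ faces of each cell, because each hole of the piece lies within one face, and so does the boundary of the disk. Build the structures (D) for these faces, for both the given and the reversed lengths.

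Let $K$ be the union of the DDGs of the cells, with the ports as terminals. For a set $X$ of ports, let $D_X$ be $D$ with all other ports deleted. Since ports are leaves of cells, distances in $K[X]$ equal distances in $D_X$. We can list the rows and columns of $K[X]$ and run (F) on it in $|X|\log^{O(1)}n$ time.

It suffices to process an internal node $(i,k)$, with set $X$ and midpoint $j$, within this time. By Lemma 13(b), $Q_j$ lies in $D_X$.

Every $v\in X$ is reachable from $a_j$ in $D_X$. To see this, take any path from $a_j$ to $v$ in $D$. Replace the part between its first and last visits to $Q_i$ by a subpath of $Q_i$, traversed in either direction. Then do the same for $Q_k$. The resulting walk is nowhere below $Q_i$ or above $Q_k$.

Add $a_j$ and $b_j$ to $K[X]$. Add arcs from $a_j$ to the vertices of $X\cup\{b_j\}$ in its cell, and arcs to $b_j$ from the ports of $X$ in its cell. Their lengths are distances within cells, obtained by $O(|X|)$ queries to (D). Now run (F) from $a_j$. Each tree arc stands for a shortest path in a cell. The tree paths thus expand to the unique shortest paths from $a_j$ in $D_X$, and these form a tree containing $Q_j$. In particular, we obtain the length of $Q_j$ and the ports on it.

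Consider $v\in X$ not on $Q_j$. In the computed tree, let the paths to $b_j$ and to $v$ diverge at $u$, along arcs $uu'$ and $uv'$. Since $u$ is $a_j$ or a port, both arcs belong to the same cell. In the shortest-path tree of that cell rooted at the leaf $u$, the vertices $u'$ and $v'$ are distinct leaves. One preorder query therefore tells us on which side the path to $v$ leaves $Q_j$. That path never meets $Q_j$ again, so $v$ lies on the same side.

This classifies each port of $X$ as below, on or above $Q_j$. The classification gives the sets of both children. Keeping with each set the lists of ports on its two bounding paths lets us test whether a child is pinched. ∎

### 5.3 The flow value

**Lemma 15.** The value $\lambda^*$ can be computed in $O(n\log\log n)$ time.

*Proof.* For each piece $B$ form its double cover, with vertices $(v,0)$ and $(v,1)$, in which exactly the edges of $Z$ switch the second coordinate. This is the preimage of $B$ under the double cover of the sphere branched at $s$ and $t$. So it is a plane graph, and its port copies lie on at most $2h$ faces.

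Using (D), compute the $L_0$-distance from $(u,0)$ to $(v,1)$ for all distinct ports $u,v$ of $B$. If the distance is finite and has $\kappa=1$, *record* the pair $(u,v)$ with that distance under the index given by its $\iota$-coordinate. There are $O(n)$ records.

Return the least of the following candidates:

1. $\mu_B$, for every piece $B$;
2. $c(C_j)$, for every midpoint $j$;
3. for every pinched leaf $(i,k)$ with common port $x$, and every record $(u,v)$ whose index is inside the leaf and which has $u,v\in X(i,k)$, the first coordinate of
$$\text{recorded distance}+\operatorname{dist}(v,x)+\operatorname{dist}(x,u),$$
where the last two distances are taken in $K[X(i,k)]$.

The third type needs two runs of (F) per leaf and constant time per record. The time bound follows from Lemma 14.

Every candidate is at least $\lambda^*$. This is clear for the first two types. A finite candidate of the third type is the capacity of a closed walk with exactly one dart of $Z$, and such a walk either has $\pi=1$ or contains a reverse dart.

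It remains to find a candidate equal to $\lambda^*$. Choose $j$ to minimize $L_0(C_j)$, so that $c(C_j)=\lambda^*$. If $C_j$ has no port, the first type gives $\lambda^*$. If $j$ is a midpoint, the second type does.

Otherwise $j$ is inside a leaf $(i,k)$ whose set contains all ports of $Q_j$ and is nonempty. So the leaf is pinched, and its common port $x$ lies on $Q_j$ by Lemma 13(b). Let $v$ and $u$ be the first and last ports on $Q_j$. They are distinct, because $C_j$ changes pieces at every port. The part $F$ of $C_j$ from $u$ through $z_j$ to $v$ lies in one piece, and it lifts to a path from $(u,0)$ to $(v,1)$.

Let $F'$ be the projection of a shortest such path. Replacing $F$ by $F'$ in $C_j$ gives a closed walk of length at most $L_0(C_j)$. Its capacity is at most $\lambda^*$, so it has no reverse dart, and hence it has an odd number of darts of $Z$. It therefore contains a simple cycle with exactly one dart $z_{j'}$. That cycle has length at least $L_0(C_{j'})\ge L_0(C_j)$.

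It follows that $L_0(F')=L_0(F)$ in all coordinates. So $(u,v)$ is recorded under $j$, and its candidate equals $c(C_j)$. ∎

### 5.4 The flow

We now compute the $L_{\lambda^*}$-distances in $H$ from $x_1$ to all ports.

**Lemma 16.** A simple path of $H$ that starts at $x_1$ and has no reverse dart uses the darts of $Z$ in increasing order of index.

*Proof.* Let the indices be $j_1,j_2,\dots$. In $D$, the path splits into disjoint paths from $x_1$ to $b_{j_1}$, from $a_{j_1}$ to $b_{j_2}$, and so on.

Suppose $j_2<j_1$. Then $j_2>1$, since $x_1$ is visited only once. Extend the first path backwards to $b_1$. Its ends now interleave with those of the second path, which is impossible. So $j_1<j_2$.

Next suppose $j_q<j_{q+1}$ but $j_{q+2}<j_{q+1}$. Then the paths from $a_{j_q}$ to $b_{j_{q+1}}$ and from $a_{j_{q+1}}$ to $b_{j_{q+2}}$ have interleaved ends. This is again impossible, and the lemma follows by induction. ∎

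Using Lemma 9 and (D), compute the $L_{\lambda^*}$-distance within each piece between every ordered pair of its ports. If this distance has $\kappa\ge1$, call the pair a *jump*. Its length is that distance, and its *key* is $\lfloor\iota/\kappa\rfloor$. The key lies between the least and greatest index used by the corresponding shortest path. There are $O(n)$ jumps, and we bucket them by key.

We maintain a label $d(v)$ for each port, using two operations.

* *Relaxing* a jump $(u,v)$ of length $w$ sets $d(v)\leftarrow\min(d(v),d(u)+w)$.
* $\mathrm{Close}(i,k)$ runs (F) on $K[X(i,k)]$, starting from the current labels, and stores the resulting labels.

Initially, the ports that share a piece with $x_1$ get their distances from $x_1$ within that piece, and all other ports get $\infty$. (If $x_1$ is itself a port, just set $d(x_1)=0$.) We then run $\mathrm{Close}(0,p+1)$, $\mathrm{Sweep}(0,p+1)$ and $\mathrm{Close}(0,p+1)$, in this order.

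```
Sweep(i,k):
  if (i,k) is a leaf of the slab tree:
     relax all jumps with key inside (i,k)
     Close(i,k)
     relax all jumps with key inside (i,k)
  else, with midpoint j:
     Sweep(i,j)
     Close(i,k)
     relax all jumps with key j
     Close(i,k)
     Sweep(j,k)
```

Each jump is relaxed once or twice. By Lemma 14, the whole procedure takes $O(n)+\nu\log^{O(1)}n$ time.

**Lemma 17.** At the end, $d(v)$ is the distance from $x_1$ to $v$ for every port $v$.

*Proof.* A label is never less than the true distance. Call it *correct* once the two are equal.

Let $P$ be the shortest path from $x_1$ to $v$, and split it at its ports. The label of its first port is correct initially. The port-to-port segments that use darts of $Z$ are jumps; call them $e_1,e_2,\dots$ in order. The path has no reverse dart, so by Lemma 16 their keys are strictly increasing.

The first Close makes the tail of $e_1$ correct, or makes $v$ correct if there are no jumps. Once the head of the last jump is correct, the final Close makes $v$ correct. It thus suffices to prove the following statement by induction on $q$.

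> (∗) The tail of $e_q$ is correct before the last relaxation of $e_q$. It is correct already before the first relaxation of $e_q$, unless $q>1$ and the keys of $e_{q-1}$ and $e_q$ are inside the same leaf.

We have just shown this for $q=1$. Assume it for $q$, and let $P_q$ be the part of $P$ from the head of $e_q$ to the tail of $e_{q+1}$.

Let $z_j$ be the last dart of $Z$ in $e_q$, and $z_{j'}$ the first in $e_{q+1}$. Between these darts, $P$ is a shortest path of $H-Z$. So $P_q$ is a subpath of $R_{jj'}$, and it contains all ports of $R_{jj'}$. Moreover,

$$\operatorname{key}(e_q)\le j<j'\le\operatorname{key}(e_{q+1}).$$

Let $(i,k)$ be the deepest node with both keys inside it. By Lemma 13(b), all ports of $P_q$ belong to $X(i,k)$. Hence, if the head of $e_q$ is correct before a call $\mathrm{Close}(i,k)$, then the tail of $e_{q+1}$ is correct after it.

*Case 1: $(i,k)$ is internal.* Its midpoint lies weakly between the two distinct keys. So one of its two calls to Close comes after all relaxations of $e_q$ and before all relaxations of $e_{q+1}$. This proves (∗) for $q+1$.

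*Case 2: $(i,k)$ is a leaf.* It has indices inside it and a nonempty set, so it is pinched. By Lemma 13(b), its common port $x$ lies on $P_q$. If the key of $e_{q-1}$ were also inside this leaf, the same argument would put $x$ on $P_{q-1}$, contradicting the simplicity of $P$.

By (∗), the first round of relaxations at this leaf therefore makes the head of $e_q$ correct. The call to Close then makes the tail of $e_{q+1}$ correct before the second round. This proves (∗) for $q+1$. ∎

The first coordinates of the labels are $\ell_{\lambda^*}$-distances in $H$, so they satisfy the hypothesis of Lemma 5 with $\varepsilon=0$. That lemma extends them to a feasible potential $\varphi$ on $H$. Then

$$f(uv)=\lambda^*\pi(uv)+\varphi(v)-\varphi(u)$$

is a feasible flow of value $\lambda^*$. The total time is $O(n\log r)+\nu\log^{O(1)}n=O(n\log\log n)$. This proves Proposition 12, and with it Theorem 1. ∎

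## 6. What remains open

Theorem 1 matches the best bound known for undirected planar graphs. Linear time remains open in both cases. I also do not know whether Theorem 2 extends to real lengths with running time $O(n\log\log n)$.
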